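\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\schr}{e^{it\Delta}}
\newcommand{\wave}{e^{it|\nabla|}}
\newcommand{\mix}[2]{L^{#1}_tL^{#2}_x}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Endpoint estimates for orthonormal waves]
{Endpoint mixed norm estimates for orthonormal waves and their applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B37, 35Q40, 35Q55, 47B10}
\keywords{orthonormal Strichartz estimates, interaction estimates, Schatten classes, wave equation, mass critical Hartree equation}

\begin{abstract}
We prove an interaction estimate between different time scales and use it to establish, in all dimensions $n\ge2$, the endpoint Strichartz estimate for orthonormal systems conjectured by Frank, Lewin, Lieb and Seiringer. We then determine the exact range of summability exponents for the Schr\"odinger equation and, when $n\ge3$, for the wave equation. As an application we solve the mass critical Hartree equation for infinitely many particles in an optimal Schatten--Lorentz class.
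\end{abstract}
\maketitle

\section{Introduction}

A single Schr\"odinger wave on $\R^n$ obeys the Strichartz estimate (\cite{s,kt})
\[\|\schr f\|_{\mix qr}\lesssim\|f\|_{L^2}\]
whenever $(q,r)$ is \emph{admissible}, that is, $q,r\ge2$, $\frac2q=n(\frac12-\frac1r)$ and $(n,q,r)\ne(2,2,\infty)$. For a system of fermions one asks for which $\alpha\ge1$ the estimate
\begin{equation}\label{ons}
\Big\|\sum_j\nu_j|\schr f_j|^2\Big\|_{\mix{q/2}{r/2}}\lesssim\|\nu\|_{\ell^\alpha}
\end{equation}
holds for all orthonormal systems $(f_j)$ in $L^2$. The triangle inequality gives $\alpha=1$, and any larger exponent reflects orthogonality.

The answer changes at the admissible pair
\[q_*=\frac{2(n+1)}n,\qquad r_*=\frac{2(n+1)}{n-1}.\]
For $r<r_*$, \eqref{ons} holds exactly when $\alpha\le 2r/(r+2)$. This is due to Frank, Lewin, Lieb and Seiringer \cite{flls} for $r\le2(n+2)/n$, and to Frank and Sabin \cite{fs} in the remaining range. At $(q_*,r_*)$ the limiting exponent is $(n+1)/n$. In \cite{flls} it was shown that \eqref{ons} fails with this exponent, and it was conjectured that the estimate survives when each $\nu_j$ is $0$ or $1$. Bez, Hong, Lee, Nakamura and Sawano \cite{bhlns} disproved the conjecture for $n=1$ by means of Kakeya sets. For $n\ge2$ it has, to our knowledge, remained open. Our first theorem confirms it.

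\begin{thm}\label{end}
Let $n\ge2$. For every orthonormal system $(f_j)$ in $L^2(\R^n)$,
\begin{equation}\label{endpoint}
\Big\|\sum_j\nu_j|\schr f_j|^2\Big\|_{\mix{\frac{n+1}n}{\frac{n+1}{n-1}}}\lesssim\|\nu\|_{\ell^{\frac{n+1}n,1}}.
\end{equation}
\end{thm}

\noindent In particular, the density of $N$ orthonormal waves has norm $O(N^{n/(n+1)})$. The Lorentz space cannot be enlarged. For any sequence outside it there is an orthonormal system whose density is not even locally integrable (Proposition \ref{sharp}).

For $r>r_*$ it was known that $\alpha<q/2$ is sufficient and $\alpha\le q/2$ is necessary \cite{fs2}. The case $\alpha=q/2$, $q>2$, was left open (see also \cite{bhlns}). When $n=1$ we have $(q_*,r_*)=(4,\infty)$. There, for $\alpha$ close to $2$, only the version of \eqref{ons} with $L^{2,\infty}_t$ in place of $L^2_t$ was available \cite{bln1,bks1}. The next theorem settles all these cases.

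\begin{thm}\label{line}
Let $n\ge1$ and let $(q,r)$ be admissible. If $r>r_*$, then \eqref{ons} holds if and only if $\alpha\le q/2$. If $r=r_*$, it holds if and only if $\alpha<q/2$.
\end{thm}

For the wave equation more than an endpoint was missing. Let
\begin{equation}\label{wadm}
2<q,r<\infty,\qquad \frac2q\le(n-1)\Big(\frac12-\frac1r\Big),\qquad s=\frac n2-\frac nr-\frac1q,
\end{equation}
and call $(q,r)$ \emph{sharp} if equality holds in the middle condition. We consider
\begin{equation}\label{onw}
\Big\|\sum_j\nu_j|\wave f_j|^2\Big\|_{\mix{q/2}{r/2}}\lesssim\|\nu\|_{\ell^\alpha}
\end{equation}
for orthonormal systems in $\dot H^s$. For sharp pairs this was proved in \cite{fs,bln2} with $\alpha\le2r/(r+2)$ if $r<2n/(n-2)$, and with $\alpha<q/2$ for larger $r$. The counterexamples of \cite{bln2} exclude only $\alpha>\min(q/2,n/(n-2s))$. The resulting gap is the subject of the survey \cite{bks2}, and the critical exponent $\alpha=q/2$ for non-sharp pairs is studied in \cite{fsw} for the Schr\"odinger equation. We close the gap for $n\ge3$.

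\begin{thm}\label{wavethm}
Let $n\ge3$ and assume \eqref{wadm}. Then \eqref{onw} holds if and only if
\begin{equation}\label{wrange}
\alpha\le\frac q2\qquad\text{and}\qquad\alpha<\frac n{n-2s}.
\end{equation}
\end{thm}

\noindent For Strichartz's original pair $q=r=2(n+1)/(n-1)$ this replaces the range $\alpha\le(n+1)/n$ of \cite{fs} by the optimal range $\alpha<n/(n-1)$. Our argument does not cover the wave equation with $n=2$.

\smallskip

The proofs have a parallel in the work of Chae, Cho and Lee \cite{ccl}, which carries Bourgain's bilinear refinement \cite{bo} over to mixed norms. A scale invariant estimate gains nothing on a single dyadic piece. They showed that the interaction of two pieces does gain a power of the ratio of their scales, and that this gain makes the dyadic sums converge. For the Hartree nonlinearity they obtained the gain by cutting the waves into cubes, so that each cube has only a bounded number of partners, and summing by orthogonality.

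We prove an estimate of this kind for operators (Proposition \ref{inter}). Here the pieces belong to the function against which the density is tested, the scale is a length of time, and intervals take the place of cubes. For the wave equation we also need a gain in the ratio of two frequencies (Proposition \ref{hhl}). Two ideas are borrowed. Splitting an operator into a bounded part and a Hilbert--Schmidt part is Cwikel's method \cite{cw}, and splitting according to the size of $|t-t'|$ goes back to Keel and Tao \cite{kt}.

\smallskip

We apply Theorem \ref{end} to the mass critical Hartree equation for a density matrix,
\begin{equation}\label{hartree}
i\partial_t\gamma=\big[-\Delta+\kappa|x|^{-2}*\rho_\gamma,\gamma\big],\qquad\gamma(0)=\gamma_0,\qquad\kappa=\pm1,
\end{equation}
where $\rho_\gamma(x)=\gamma(x,x)$. If $\gamma_0$ has rank one, this is the Hartree equation of \cite{ccl}, whose large data theory in $L^2$ was recently settled in \cite{mmrz}. Data of infinite trace were treated in \cite{ls,fs} for subcritical interactions.

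\begin{thm}\label{hart}
Let $n\ge3$, $p=(n+1)/n$, and let $\gamma_0\in\Sch^{p,1}$ be self-adjoint. On some interval $J$ around $0$, \eqref{hartree} has a unique solution $\gamma\in C(J;\Sch^{p,1})$ with $\rho_\gamma\in\mix{q_*/2}{r_*/2}(J\times\R^n)$, and it depends continuously on $\gamma_0$. If $\|\gamma_0\|_{\Sch^{p,1}}$ is small, then $J=\R$ and $e^{-it\Delta}\gamma(t)\schr$ converges in $\Sch^{p,1}$ as $t\to\pm\infty$.
\end{thm}

\noindent No weaker condition on the eigenvalues of $\gamma_0$ allows such an iteration. By Proposition \ref{sharp}, the time integral of the potential generated by the free evolution can otherwise be infinite at every point.

\smallskip

Section 2 contains the interaction estimate and the proofs of Theorems \ref{end} and \ref{line}. Section 3 deals with the wave equation and Section 4 with the Hartree equation. The necessary conditions are collected in the Appendix.

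\smallskip

We use the following notation.

\smallskip
\noindent$\bullet$ $A\lesssim B$ means $A\le CB$, where $C$ depends only on $n$ and the exponents. We write $p'$ for the conjugate exponent and $\langle x\rangle=(1+|x|^2)^{1/2}$.

\smallskip
\noindent$\bullet$ $\|\nu\|_{\ell^{p,1}}=\sum_jj^{1/p-1}\nu_j^*$, where $\nu^*$ is the decreasing rearrangement of $|\nu|$. The spaces $\Sch^\alpha$ and $\Sch^{p,1}$ consist of the compact operators with singular values in $\ell^\alpha$ and $\ell^{p,1}$. The operator norm is $\|\cdot\|$.

\smallskip
\noindent$\bullet$ $P_K$, $K\in2^{\mathbb Z}$, are the Littlewood--Paley projections. Their symbols are radial, take values in $[0,1]$, and are supported in $K/2\le|\xi|\le2K$.

\smallskip
\noindent$\bullet$ By monotone convergence it suffices to prove our estimates for finite sums with $\nu_j\ge0$. The function $\sum\nu_j|Tg_j|^2$ depends only on $T$ and on the operator $\gamma=\sum\nu_j|g_j\rangle\langle g_j|$. Hence the estimates also apply to families $(g_j)$ which are not orthonormal, with the eigenvalues of $\gamma$ on the right hand side.

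\section{Mixed norm interaction estimates}

Let $U(t)$ be a strongly continuous, uniformly bounded family of operators on $L^2(\R^n)$. Let $\phi$ be an even probability measure on $\R^n$; it will be the Dirac mass until Section 3. For bounded, compactly supported $v\ge0$ put $G_t(v)=(\phi*v)^{1/2}U(t)$. We assume that for $t\ne t'$
\begin{align}
\|G_t(v_1)G_{t'}(v_2)^*\|&\lesssim|t-t'|^{-\beta}\|v_1\|_{L^{m_1}}^{1/2}\|v_2\|_{L^{m_1}}^{1/2},\label{H1}\\
\|G_t(v_1)G_{t'}(v_2)^*\|_{\Sch^2}^2&\lesssim\Lambda|t-t'|^{-\sigma}\|v_1\|_{L^{m_0}}\|v_2\|_{L^{m_0}},\label{H2}
\end{align}
where $0\le\beta<1<\sigma$, $1\le m_0\le2$, $m_0<m_1\le\infty$ and $\Lambda>0$. No implicit constant will depend on $\Lambda$ or $\phi$.

A \emph{potential} is a bounded, compactly supported function $V\ge0$ on $\R^{1+n}$. It defines a bounded operator
\[B_V:L^2(\R^n)\to L^2(\R^{1+n}),\qquad(B_Vf)(t)=G_t(V(t))f.\]
For orthonormal $f_1,\dots,f_N$ we write $\varrho_N=\phi*\sum_{j\le N}|U(t)f_j|^2$, so that
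\begin{equation}\label{dual}
\iint V\varrho_N\,dxdt=\sum_{j\le N}\|B_Vf_j\|_{L^2}^2.
\end{equation}
We say that $V$ has \emph{scale} $\tau>0$ and \emph{weight} $w$ if
\[\|V\|_{\mix\infty{m_1}}\le\tau^{\beta-1},\qquad w=\Lambda\tau^{1-\sigma}\|V\|_{\mix2{m_0}}^2.\]
Finally, an operator is \emph{of type} $(x,y)$ if it can be written as $A'+A''$ with $\|A'\|\le x$ and $\|A''\|_{\Sch^2}^2\le y$. An operator and its adjoint have the same types.

\begin{prop}\label{inter}
Let $V_1,V_2$ be potentials with scales $\tau_1\le\tau_2$ and weights $w_1,w_2$. Put $\delta=\frac18\min(1-\beta,\sigma-1)$. Then $B_{V_1}B_{V_2}^*$ is of type
\[\Big(C\Big(\frac{\tau_1}{\tau_2}\Big)^\delta,\ C\Big(\frac{\tau_1}{\tau_2}\Big)^\delta(w_1+w_2)\Big).\]
\end{prop}

We need an elementary lemma on types.

\begin{lem}\label{type}
$(1)$ If $DD^*$ is of type $(x,y)$ with $x>0$, then $D$ is of type $(\sqrt{2x},2y/x)$.

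\noindent$(2)$ Let $V_i$ be finitely many potentials and let $B_{V_i}B_{V_k}^*$ be of type $(x_{ik},y_{ik})$, where $x_{ik}=x_{ki}$, $\sup_i\sum_kx_{ik}\le x$ and $\sum_{i,k}y_{ik}\le y$. Then
\[\iint\Big(\sum_iV_i\Big)\varrho_N\,dxdt\le xN+(yN)^{1/2}.\]
\end{lem}

\begin{proof}
If $DD^*$ is of type $(x,y)$ and $\Gamma$ is an orthogonal projection of rank at most $N$, then
\begin{equation}\label{proj}
\|\Gamma D\|_{\Sch^2}^2=\Tr(\Gamma DD^*\Gamma)\le xN+(yN)^{1/2}.
\end{equation}
For (1), let $\Gamma$ be the spectral projection of $DD^*$ for $(2x,\infty)$. A subprojection of rank $N$ satisfies $2xN\le xN+(yN)^{1/2}$, so $\Gamma$ has rank at most $y/x^2$. Now \eqref{proj} gives $\|\Gamma D\|_{\Sch^2}^2\le2y/x$, while $\|(1-\Gamma)D\|^2\le2x$.

For (2), let $Df=(B_{V_i}f)_i\in\bigoplus_iL^2(\R^{1+n})$. The blocks of $DD^*$ are $B_{V_i}B_{V_k}^*$. By Schur's test for the bounded parts and orthogonality for the Hilbert--Schmidt parts, $DD^*$ is of type $(x,y)$. Let $\Gamma$ project onto the span of $Df_1,\dots,Df_N$. By \eqref{dual} the integral equals $\sum_j\|\Gamma Df_j\|^2\le\|\Gamma D\|_{\Sch^2}^2$, and we apply \eqref{proj}.
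\end{proof}

\subsection*{Proof of Proposition \ref{inter}}
The operator $B_{V_i}B_{V_k}^*$ has the operator valued kernel $G_t(V_i(t))G_{t'}(V_k(t'))^*$. For $E\subset\R^2$ let $A_{ik}^E$ be the operator obtained on multiplying this kernel by $1_E(t,t')$. From \eqref{H1}, \eqref{H2} and Young's inequality in time we get, for any $\tau>0$,
\begin{align}
\|A^E_{ik}\|&\lesssim\tau^{1-\beta}\|V_i\|_{\mix\infty{m_1}}^{1/2}\|V_k\|_{\mix\infty{m_1}}^{1/2}&&\text{if }E\subset\{|t-t'|\le\tau\},\label{near}\\
\|A^E_{ik}\|_{\Sch^2}^2&\lesssim\Lambda\tau^{1-\sigma}\|V_i\|_{\mix2{m_0}}\|V_k\|_{\mix2{m_0}}&&\text{if }E\subset\{|t-t'|\ge\tau\}.\label{far}
\end{align}
Set $\epsilon=\tau_1/\tau_2$ and choose the intermediate scale $\tau=\epsilon^{1/4}\tau_2$. Let $I_l=[l\tau,(l+1)\tau)$ for $l\in\mathbb Z$, and let $E$ be the union of the squares $I_l\times I_{l'}$ with $|l-l'|\le1$. Then $B_{V_1}B_{V_2}^*=A_{12}^{E^c}+A_{12}^E$.

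\smallskip
\noindent\textbf{Distant intervals.} On $E^c$ we have $|t-t'|\ge\tau$. So \eqref{far} yields
\[\|A_{12}^{E^c}\|_{\Sch^2}^2\lesssim\Big(\frac{\sqrt{\tau_1\tau_2}}\tau\Big)^{\sigma-1}(w_1w_2)^{1/2}=\epsilon^{\frac{\sigma-1}4}(w_1w_2)^{1/2}.\]

\noindent\textbf{Neighbouring intervals.} Define $D_i:\ell^2(\mathbb Z;L^2(\R^n))\to L^2(\R^{1+n})$ by
\[D_i\big((g_l)_l\big)=\sum_l1_{I_l}(t)B_{V_i}g_l.\]
If $S$ is the shift on $\ell^2(\mathbb Z;L^2)$ and $F=\bigcup_lI_l\times I_l$, then
\[A_{12}^E=D_1(S^{-1}+1+S)D_2^*,\qquad D_iD_i^*=A_{ii}^F.\]
The intervals are short compared with the scale of $V_2$. Indeed, by \eqref{near},
\[\|D_2\|^2\lesssim(\tau/\tau_2)^{1-\beta}=\epsilon^{\frac{1-\beta}4}.\]
For $D_1$ we cut $F$ once more, at $|t-t'|=\tau_1$. Then \eqref{near} and \eqref{far} show that $D_1D_1^*$ is of type $(C,Cw_1)$. By Lemma \ref{type}(1) the same is true of $D_1$, with another $C$. Therefore $A_{12}^E$ is of type
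\[\big(C\epsilon^{\frac{1-\beta}8},\,C\epsilon^{\frac{1-\beta}4}w_1\big).\]
Adding the two contributions proves the proposition.\qed

\smallskip

The gain allows us to sum over all scales without loss.

\begin{cor}\label{abs}
Assume \eqref{H1} and \eqref{H2}, and define $a,m$ by
\begin{equation}\label{am}
a=2+\frac{\sigma-1}{1-\beta},\qquad\frac1m=\frac2a\cdot\frac1{m_0}+\Big(1-\frac2a\Big)\frac1{m_1}.
\end{equation}
Then for every orthonormal system $(f_j)$,
\[\Big\|\phi*\sum_j\nu_j|U(t)f_j|^2\Big\|_{\mix{a'}{m'}}\lesssim\Lambda^{1/a}\|\nu\|_{\ell^{a',1}}.\]
\end{cor}

\begin{proof}
Let $V$ be a potential and $h(t)=\|V(t)\|_{L^m}$. Where $V$ and $h$ are positive, define $\Theta(t,x)$ by
\[\Theta^{\beta-1}=V^{1-m/m_1}h^{m/m_1}.\]
For dyadic $\tau$ put $V_\tau=V1_{\{\tau\le\Theta<2\tau\}}$. If $m_1=\infty$, then $V_\tau\le\tau^{\beta-1}$. Otherwise
\[\int V_\tau^{m_1}dx\le\tau^{(\beta-1)m_1}h^{-m}\int V^mdx=\tau^{(\beta-1)m_1}.\]
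In both cases $V_\tau$ has scale $\tau$. Let $w_\tau$ be its weight. By \eqref{am} we have $1-\sigma=(\beta-1)(a-2)$ and $\frac a2=\frac m{m_0}+\frac{a-2}2\frac m{m_1}$. Consequently
\[\Theta^{\frac{1-\sigma}2}V=V^{m/m_0}h^{\frac a2-\frac m{m_0}},\]
and so
\[\tau^{1-\sigma}\|V_\tau(t)\|_{L^{m_0}}^2\lesssim h(t)^a\Big(h(t)^{-m}\int V_\tau^m\,dx\Big)^{2/m_0}.\]
Since $m_0\le2$, summation in $\tau$ and integration in $t$ give $\sum_\tau w_\tau\lesssim\Lambda\|V\|_{\mix am}^a$.

Apply Proposition \ref{inter} and Lemma \ref{type}(2) to finitely many $V_\tau$. We may take $x=C$ and $y=C\sum_\tau w_\tau$. By monotone convergence,
\[\iint V\varrho_N\,dxdt\lesssim N+\Lambda\|V\|_{\mix am}^a.\]
Multiplying $V$ by a constant, we may assume that the two terms on the right are equal. Duality then gives $\|\varrho_N\|_{\mix{a'}{m'}}\lesssim\Lambda^{1/a}N^{1/a'}$. Finally, if $\nu_j$ decreases to zero, then
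\begin{equation}\label{abel}
\phi*\sum_j\nu_j|U(t)f_j|^2=\sum_N(\nu_N-\nu_{N+1})\varrho_N,
\end{equation}
and $\sum_N(\nu_N-\nu_{N+1})N^{1/a'}$ is comparable to $\|\nu\|_{\ell^{a',1}}$.
\end{proof}

\subsection{Proof of Theorem \ref{end}: The endpoint estimate}
Let $U(t)=\schr$ and $n\ge2$. The kernel of $U(t)U(t')^*$ has modulus $C|t-t'|^{-n/2}$. Hence \eqref{H2} holds with $m_0=1$, $\sigma=n$ and $\Lambda=1$. By the dispersive estimate and H\"older's inequality, \eqref{H1} holds for every $0\le\beta<1$ with $m_1=n/(2\beta)$.

As $\beta$ runs over $[0,1)$, the number $a$ in \eqref{am} runs over $[n+1,\infty)$, and $\frac2a+\frac nm=2$. This relation says that $(2a',2m')$ is admissible. Corollary \ref{abs} therefore gives
\begin{equation}\label{restr}
\Big\|\sum_j\nu_j|\schr f_j|^2\Big\|_{\mix{q/2}{r/2}}\lesssim\|\nu\|_{\ell^{q/2,1}}
\end{equation}
for all admissible pairs with $2<q\le q_*$. The case $q=q_*$ is \eqref{endpoint}.\qed

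\subsection{Proof of Theorem \ref{line}: The remaining exponents}
Necessity is proved in the Appendix. For sufficiency we use real interpolation, as in \cite{bhlns}.

\begin{lem}\label{real}
Let $1<p_i,k_i<\infty$ with $p_0\ne p_1$ and $k_0\ne k_1$, and let a linear map be bounded from $\ell^{p_i,1}$ to $\mix{p_i}{k_i}$ with norm $M_i$, $i=0,1$. Let $0<\theta<1$ and $(\frac1p,\frac1k)=(1-\theta)(\frac1{p_0},\frac1{k_0})+\theta(\frac1{p_1},\frac1{k_1})$. If $p\le k$, the map is bounded from $\ell^p$ to $\mix pk$ with norm $\lesssim M_0^{1-\theta}M_1^\theta$.
\end{lem}

\begin{proof}
We have $(\ell^{p_0,1},\ell^{p_1,1})_{\theta,p}=\ell^p$. By the Lions--Peetre formula,
\[(\mix{p_0}{k_0},\mix{p_1}{k_1})_{\theta,p}=L^p_t\big((L^{k_0},L^{k_1})_{\theta,p}\big)=L^p_tL^{k,p}_x\]
(see \cite[1.18.4, 1.18.6]{tr}). Since $p\le k$, $L^{k,p}\subset L^k$.
\end{proof}

\noindent\textbf{Case $n\ge2$.} If $r=r_*$ and $\alpha<q/2$, we use Theorem \ref{end} and $\ell^\alpha\subset\ell^{q/2,1}$. If $2<q<q_*$, then $q<r$, and Lemma \ref{real} applied to two instances of \eqref{restr} gives $\alpha=q/2$. If $q=2$, then $\alpha=1$ follows from the endpoint Strichartz estimate \cite{kt}.

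\smallskip
\noindent\textbf{Case $n=1$.} Now \eqref{H1} holds with $\beta=\frac12$, $m_1=1$, and \eqref{H2} holds with $\sigma=m_0=\Lambda=1$. The latter is borderline and costs a logarithm. We claim that
\begin{equation}\label{log}
\|\varrho_N\|_{\mix2\infty}\lesssim(N\log2N)^{1/2}.
\end{equation}
In view of \eqref{abel}, this gives \eqref{ons} for all $\alpha<2$.

Let $V$ be a potential with $\|V\|_{\mix21}=1$. For $i\in\mathbb Z$ put
\[T_i=\{t:2^i\le\|V(t)\|_{L^1}<2^{i+1}\},\qquad V_i=1_{T_i}V,\qquad w_i=2^{2i}|T_i|.\]
Then $\sum w_i\le1$. For $i\ge k$ we cut the kernel of $B_{V_i}B_{V_k}^*$ at $|t-t'|=\tau:=2^{-2i}N^{-2}$. By \eqref{near}, which uses only \eqref{H1}, the inner part has norm $\lesssim2^{-(i-k)/2}N^{-1}$. The squared Hilbert--Schmidt norm of the outer part is bounded by a constant times
\begin{align*}
2^{i+k}\int_{T_i}\int_{T_k}\frac{1_{\{|t-t'|\ge\tau\}}}{|t-t'|}\,dt'dt
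&\lesssim2^{i+k}|T_i|\log\Big(2+\frac{|T_k|}\tau\Big)\\
&\lesssim2^{-(i-k)}(i-k+\log2N)\,w_i.
\end{align*}
Here we used $|T_k|\le2^{-2k}$. Thus Lemma \ref{type}(2) applies with $x=C/N$ and $y=C\log2N$, and \eqref{log} follows by duality.\qed

\section{The wave equation}

In this section $n\ge3$ and $U(t)=\wave\chi(|\nabla|)$, where $\chi\in C_0^\infty((\frac14,4))$ is real and equals $1$ on $[\frac12,2]$. We set
\[\phi_\mu(x)=c_n\mu^n\langle\mu x\rangle^{-n-1},\qquad\int\phi_\mu=1,\]
and we write $\alpha(q,r)=n/(n-2s)$, so that $\frac1{\alpha(q,r)}=\frac2r+\frac2{nq}$. The role of $(q_*,r_*)$ is now played by the sharp pair
\[q_w=\frac{2(n^2+1)}{n(n-1)},\qquad r_w=\frac{2(n^2+1)}{(n-1)^2}.\]
A computation shows that for sharp pairs
\begin{equation}\label{alphaw}
\frac1{\alpha(q,r)}=1-\frac{q_w-2}q.
\end{equation}
So among sharp pairs, $\alpha(q,r)>q/2$ exactly when $q<q_w$. Moreover \eqref{wrange} forces $\alpha\le q_w/2<2$ for these pairs.

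The next proposition says that waves of unit frequency produce little density at frequencies below $\mu$.

\begin{prop}\label{hhl}
Let $(q,r)$ be sharp and let $\alpha$ satisfy \eqref{wrange}. There is $\delta>0$ such that, for all $\mu>0$ and all orthonormal systems in $L^2$,
\[\Big\|\phi_\mu*\sum_j\nu_j|U(t)f_j|^2\Big\|_{\mix{q/2}{r/2}}\lesssim\mu^\delta\|\nu\|_{\ell^\alpha}.\]
\end{prop}

\begin{proof}
The operator $U(t)U(t')^*$ is convolution with a function $k_{t-t'}$. By stationary phase, for any $M$,
\begin{equation}\label{kernel}
|k_t(x)|\lesssim_M\langle t\rangle^{-\frac{n-1}2}\langle|x|-|t|\rangle^{-M}.
\end{equation}
Hence \eqref{H1} holds with $\phi=\phi_\mu$, any $0\le\beta<1$ and $m_1=(n-1)/(2\beta)$. The left hand side of \eqref{H2} equals
\[\int(\phi_\mu*v_1)\cdot\big(|k_{t-t'}|^2*\phi_\mu*v_2\big)\,dx.\]
If $dS_R$ denotes surface measure on the sphere of radius $R$, then \eqref{kernel} gives
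\begin{equation}\label{spheres}
|k_t|^2\,dx\lesssim\langle t\rangle^{-(n-1)}\int_0^\infty\langle R-|t|\rangle^{-2M}dS_R\,dR.
\end{equation}
We use this in two ways. (The shape of the kernel was also exploited in Hilbert--Schmidt norms in \cite{kks}, for maximal estimates.)

First, by Littman's theorem \cite{li}, convolution with $dS_1$ is bounded from $L^{(n+1)/n}$ to $L^{n+1}$. By scaling, the norm for $dS_R$ is $CR^{n-1-\sigma}$ with $\sigma=\frac{n(n-1)}{n+1}$. So \eqref{spheres} and Young's inequality give \eqref{H2} with
\[m_0=\frac{n+1}n,\qquad\sigma=\frac{n(n-1)}{n+1},\qquad\Lambda=1.\]
Note that $\sigma>1$ because $n\ge3$. With $\beta=0$, \eqref{am} gives $a=\frac{n^2+1}{n+1}$ and $m=\frac{n^2+1}{2n}$, that is, $(2a',2m')=(q_w,r_w)$. By Corollary \ref{abs}, the map $\nu\mapsto\phi_\mu*\sum\nu_j|U(t)f_j|^2$ is bounded
\begin{equation}\label{w1}
\text{from }\ell^{q_w/2,1}\text{ to }\mix{q_w/2}{r_w/2},\text{ with norm }\lesssim1.
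\end{equation}

Second, $dS_R$ gives mass $O(d^{n-1})$ to every ball of radius $d$. Hence $\|\phi_\mu*dS_R\|_{L^\infty}\lesssim\mu$ for all $R$. So \eqref{spheres} also gives \eqref{H2} with
\[m_0=1,\qquad\sigma=n-1,\qquad\Lambda=\mu.\]
Letting $\beta$ vary, we find that for every sharp pair $(q_1,r_1)=(2a',2m')$ with $n\le a<\infty$ the same map is bounded
\begin{equation}\label{w2}
\text{from }\ell^{q_1/2,1}\text{ to }\mix{q_1/2}{r_1/2},\text{ with norm }\lesssim\mu^{1/a}.
\end{equation}

\noindent\textbf{Case $q<q_w$.} Choose $a$ so large that $q_1<q$. Since $q<q_w<r_w<r$, Lemma \ref{real} applies to \eqref{w1} and \eqref{w2}. It gives the assertion with $\alpha=q/2$.

\smallskip
\noindent\textbf{Case $q\ge q_w$.} Take a sharp pair $(q_0,r_0)$ with $q_0<q_w$. By the first case, $\|\varrho_N\|_{\mix{q_0/2}{r_0/2}}\lesssim\mu^{\delta_0}N^{2/q_0}$. Also $\|\varrho_N\|_{\mix\infty1}\lesssim N$. H\"older's inequality yields
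\[\|\varrho_N\|_{\mix{q/2}{r/2}}\lesssim\mu^{\delta_0q_0/q}N^{1-(q_0-2)/q}.\]
By \eqref{alphaw}, the exponent of $N$ tends to $1/\alpha(q,r)$ as $q_0\to q_w$. So we can make it smaller than $1/\alpha$, and \eqref{abel} finishes the proof.
\end{proof}

\begin{cor}\label{unit}
Assume \eqref{wadm} and \eqref{wrange}. Then for all orthonormal systems in $L^2$,
\[\Big\|\sum_j\nu_j|U(t)f_j|^2\Big\|_{\mix{q/2}{r/2}}\lesssim\|\nu\|_{\ell^\alpha}.\]
\end{cor}

\begin{proof}
The density $\rho=\sum\nu_j|U(t)f_j|^2$ is nonnegative and has spatial Fourier support in $|\xi|\le8$. Thus $\rho\lesssim\phi_1*\rho$, and Proposition \ref{hhl} settles the sharp pairs. By Bessel's inequality the estimate holds for $q=r=\alpha=\infty$. Complex interpolation with this bound allows us to multiply $(q,r,\alpha)$ by any number $\lambda\ge1$. Bernstein's inequality allows us to increase $r$.

If $q/r\ge q_w/r_w$, then $(q,r)=\lambda(q_0,r_0)$ with $\lambda\ge1$, where $(q_0,r_0)$ is sharp and $q_0\ge q_w$. Since $\alpha(q,r)=\lambda\alpha(q_0,r_0)$, we obtain all $\alpha<\alpha(q,r)$.

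If $q/r<q_w/r_w$, choose a sharp pair with $q_0<q_w$, $q_0\le q$ and $q_0/r_0\ge q/r$. One can take $q_0=q$ if $q<q_w$, and $q_0$ slightly below $q_w$ otherwise. Multiplying $(q_0,r_0,q_0/2)$ by $q/q_0$ and increasing the second entry to $r$, we obtain $\alpha=q/2$.
\end{proof}

\subsection{Proof of Theorem \ref{wavethm}: Summation over frequencies}
Necessity is shown in the Appendix, so we assume \eqref{wrange}. Put $g_j=|\nabla|^sf_j$ and
\begin{gather*}
\gamma=\sum_j\nu_j|g_j\rangle\langle g_j|,\qquad M_K=K^s|\nabla|^{-s}P_K,\\
\gamma_K=M_K\gamma M_K,\qquad\rho_K=\sum_j\nu_j|P_K\wave f_j|^2.
\end{gather*}
Then $K^{2s}\rho_K$ is the density of $\wave\gamma_Ke^{-it|\nabla|}$. Interpolation between $\alpha=1$ and $\alpha=\infty$ gives
\begin{equation}\label{pinch}
\sum_K\|\gamma_K\|_{\Sch^\alpha}^\alpha\lesssim\|\nu\|_{\ell^\alpha}^\alpha.
\end{equation}
By the Hilbert space valued Littlewood--Paley inequality in $L^r_x$, it is enough to estimate $\sum_K\rho_K$ in $\mix{q/2}{r/2}$. Observe that $\alpha\le\min(q/2,r/2)$.

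\smallskip
\noindent\textbf{Sharp pairs.} We have $\rho_K=\sum_{\mu\le8}P_{\mu K}\rho_K$, where $\mu$ is dyadic. Since $\rho_K\ge0$, also $|P_{\mu K}\rho_K|\lesssim\phi_{\mu K}*\rho_K$. Rescaling Proposition \ref{hhl}, we get
\[\|P_{\mu K}\rho_K\|_{\mix{q/2}{r/2}}\lesssim\mu^\delta\|\gamma_K\|_{\Sch^\alpha}.\]
Fix $\mu$. As $\alpha\le\min(2,r/2,q/2)$, the Littlewood--Paley inequality in $L^{r/2}_x$, Minkowski's inequality and \eqref{pinch} give
\[\Big\|\sum_KP_{\mu K}\rho_K\Big\|_{\mix{q/2}{r/2}}\lesssim\Big(\sum_K\|P_{\mu K}\rho_K\|_{\mix{q/2}{r/2}}^\alpha\Big)^{1/\alpha}\lesssim\mu^\delta\|\nu\|_{\ell^\alpha}.\]
Summation over $\mu\le8$ yields \eqref{onw}.

\smallskip
\noindent\textbf{Non-sharp pairs.} Define $r_\pm$ by $2n/r_\pm=2n/r\mp\epsilon$. For small $\epsilon>0$ the triples $(q,r_\pm,\alpha)$ satisfy the hypotheses of Corollary \ref{unit}. By rescaling, the function
\[h_K(t)=\max_\pm K^{\mp\epsilon}\|\rho_K(t)\|_{L^{r_\pm/2}}\]
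obeys $\|h_K\|_{L^{q/2}}\lesssim\|\gamma_K\|_{\Sch^\alpha}$. Since $L^{r/2}=(L^{r_+/2},L^{r_-/2})_{1/2,r/2}$, the $J$-method of real interpolation gives
\[\Big\|\sum_K\rho_K(t)\Big\|_{L^{r/2}}\lesssim\Big(\sum_Kh_K(t)^{r/2}\Big)^{2/r}\le\Big(\sum_Kh_K(t)^\alpha\Big)^{1/\alpha}.\]
We take the $L^{q/2}_t$ norm and use Minkowski's inequality and \eqref{pinch}.\qed

\section{Well-posedness of the Hartree equation}

Let $n\ge3$, $p=\frac{n+1}n$, $k=\frac{n+1}{n-1}$ and $m=\frac{n(n+1)}2$. For an interval $J\ni0$ put
\[Y=\mix pm(J\times\R^n),\qquad X=\mix{2p'}{2m'}(J\times\R^n).\]
The pair $(2p',2m')$ is admissible, and convolution with $|x|^{-2}$ maps $L^k$ to $L^m$ by the Hardy--Littlewood--Sobolev inequality.

For real $V\in Y$, the equation $i\partial_tu+\Delta u=Vu$ has a unitary propagator $U_V(t)$, with $U_V(0)=1$ \cite{ya}. If $V,V'$ are small in $Y$, the Strichartz estimates give
\begin{equation}\label{UV}
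\|U_V\|_{L^2\to X}\lesssim1,\qquad\|U_V-U_{V'}\|_{L^2\to X\cap\mix\infty2}\lesssim\|V-V'\|_Y.
\end{equation}
Write $\gamma_0=\sum\nu_j|f_j\rangle\langle f_j|$ with $(f_j)$ orthonormal, and let $M=\|\gamma_0\|_{\Sch^{p,1}}$. A solution of \eqref{hartree} means $\gamma(t)=U_V(t)\gamma_0U_V(t)^*$, where $V\in Y$ satisfies
\[V=\Phi(V):=\kappa|x|^{-2}*\sum_j\nu_j|U_V(t)f_j|^2.\]
For a family of operators $G=G(t)$ set
\[\tn G=\Big\|\Big(\sum_j|\nu_j|\,|G(t)f_j|^2\Big)^{1/2}\Big\|_{\mix{2p}{2k}(J\times\R^n)}.\]
If $T$ is bounded on $L^2$, the eigenvalues of $T|\gamma_0|T^*$ are at most $\|T\|^2\nu_j^*$. So Theorem \ref{end} gives
\begin{equation}\label{free}
\tn{\schr T}\lesssim M^{1/2}\|T\|.
\end{equation}

\begin{lem}\label{duh}
If $F\in Y$ and $G:L^2\to X$ is bounded, then
\[\tn{\int_0^te^{i(t-t')\Delta}F(t')G(t')\,dt'}\lesssim M^{1/2}\|F\|_Y\|G\|_{L^2\to X}.\]
\end{lem}

\begin{proof}
We follow Christ and Kiselev \cite{ck}. We may assume that $J\subset[0,\infty)$, $\|F\|_Y^p=\frac12$ and $\|G\|_{L^2\to X}=1$. For $l\ge1$ and $1\le i\le2^l$ put
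\begin{gather*}
I_{l,i}=\Big\{t\in J:(i-1)2^{-l}\le\int_0^t\|F(t')\|_{L^m}^p\,dt'<i2^{-l}\Big\},\\
T_{l,i}=\int_{I_{l,i}}e^{-it'\Delta}F(t')G(t')\,dt'.
\end{gather*}
H\"older's inequality and the dual Strichartz estimate give $\|T_{l,i}\|\lesssim2^{-l/p}$. The operator in the lemma equals
\[\sum_{l\ge1}\ \sum_{i\text{ even}}1_{I_{l,i}}(t)\,\schr T_{l,i-1}.\]
For fixed $l$ the intervals are disjoint. By \eqref{free}, the $l$-th term therefore has norm $\lesssim M^{1/2}(2^l2^{-2l})^{1/(2p)}$, which is summable in $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hart}]
Let $\eta=\tn{\schr}$, and let $V,V'$ be real with norms at most $R$ in $Y$, where $R$ is small. Duhamel's formula expresses $U_V-\schr$ through $VU_V$. It expresses $U_V-U_{V'}$ through $(V-V')U_V+V'(U_V-U_{V'})$. Thus Lemma \ref{duh} and \eqref{UV} give
\[\tn{U_V}\le\eta+CRM^{1/2},\qquad\tn{U_V-U_{V'}}\lesssim M^{1/2}\|V-V'\|_Y.\]
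It follows that
\begin{align*}
\|\Phi(V)\|_Y&\lesssim\eta^2+R^2M,\\
\|\Phi(V)-\Phi(V')\|_Y&\lesssim(\eta M^{1/2}+RM)\|V-V'\|_Y.
\end{align*}
Take $R=c/(1+M)$ with $c$ small. If $\eta$ is small in terms of $M$, then $\Phi$ maps the ball of radius $R$ into the ball of radius $R/2$, with Lipschitz constant at most $\frac12$. By \eqref{free}, $\eta$ is finite and tends to zero as $J$ shrinks. If $M$ is small, then $\eta\lesssim M^{1/2}$ is small enough with $J=\R$.

This gives the solution. It is continuous in $\Sch^{p,1}$, because $U_V$ is strongly continuous and finite rank operators are dense. On a short interval any two solutions with the same data have potentials in the above ball, so they agree there. Restarting at later times gives uniqueness on $J$.

The map $\Phi$ is linear in $\gamma_0$. Replacing $\gamma_0$ by $\gamma_0+\gamma_1$ thus adds to $\Phi$ a map whose size and Lipschitz constant on the ball are $O(\|\gamma_1\|_{\Sch^{p,1}})$. So the fixed point moves by $O(\|\gamma_1\|_{\Sch^{p,1}})$, and \eqref{UV} gives continuous dependence.

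Finally, let $J=\R$ and $\Omega(t)=e^{-it\Delta}U_V(t)$. Then
\[\|\Omega(t)-\Omega(t')\|\lesssim\|V\|_{\mix pm([t',t]\times\R^n)}.\]
Hence $\Omega(t)$ converges in operator norm as $t\to\pm\infty$, and $\Omega(t)\gamma_0\Omega(t)^*$ converges in $\Sch^{p,1}$.
\end{proof}

\section*{Appendix}
\setcounter{section}{1}\renewcommand{\thesection}{\Alph{section}}\setcounter{thm}{0}

The examples below are variants of those in \cite{flls,fs2,bln2}. Let $Z=\{(t,x):|t|\le1,\ |x|\le1\}$.

\subsection*{The condition $\alpha\le q/2$}
Let $U(t)$ be either free propagator, and let $f$ be a normalized function with $\widehat f\in C_0^\infty(\R^n\setminus\{0\})$. Put $f_j=U(-jT)f$ for $1\le j\le N$. As $T\to\infty$, the Gram matrix of the $f_j$ tends to the identity. Hence the $\Sch^\alpha$ norm of $\sum|f_j\rangle\langle f_j|$ tends to $N^{1/\alpha}$. On $[jT,jT+1]$ the density is at least $|U(t-jT)f|^2$, so its mixed norm is $\gtrsim N^{2/q}$. Therefore \eqref{ons} and \eqref{onw} require $\alpha\le q/2$.

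\subsection*{The critical pair}
The following proposition also excludes $\alpha\ge q_*/2$ when $r=r_*$.

\begin{prop}\label{sharp}
Let $n\ge1$ and $p=(n+1)/n$. Suppose that $\nu_j$ decreases to zero and $\nu\notin\ell^{p,1}$. Then there is an orthonormal system $(f_j)$ in $L^2$ such that $\iint_Z\sum_j\nu_j|\schr f_j|^2\,dxdt=\infty$.
\end{prop}

\begin{proof}
Let $H=B_V^*B_V$ with $V=1_Z$ and $U(t)=\schr$. By \eqref{endpoint} or \eqref{log}, $\sum_{j\le N}\langle Hf_j,f_j\rangle=o(N)$ uniformly over orthonormal systems. So $H$ is compact. Let $\lambda_1\ge\lambda_2\ge\cdots$ be its eigenvalues and let $f_j$ be corresponding orthonormal eigenfunctions.

Let $g$ be the normalized Gaussian and $g_{y,\xi}(x)=e^{ix\cdot\xi}g(x-y)$. For $K\ge1$ put
\begin{gather*}
E=\{(y,\xi):|\xi|\le K,\ |y+2t\xi|\le2\text{ for some }|t|\le1\},\\
\gamma=(2\pi)^{-n}\int_E|g_{y,\xi}\rangle\langle g_{y,\xi}|\,dyd\xi.
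\end{gather*}
Then $0\le\gamma\le1$ and $\Tr\gamma\lesssim K^{n+1}$. Since $|\schr g_{y,\xi}(x)|=|\schr g(x-y-2t\xi)|$, the density of $\schr\gamma e^{-it\Delta}$ is $\gtrsim K^n$ on $Z$. Thus $\Tr(\gamma H)\gtrsim K^n$. Taking $K=cN^{1/(n+1)}$, we deduce from Ky Fan's maximum principle that $\sum_{j\le N}\lambda_j\gtrsim N^{1/p}$. The integral in question equals
\[\sum_j\nu_j\lambda_j=\sum_N(\nu_N-\nu_{N+1})\sum_{j\le N}\lambda_j\gtrsim\|\nu\|_{\ell^{p,1}}=\infty.\qedhere\]
\end{proof}

\subsection*{The condition $\alpha<n/(n-2s)$}
Let $\gamma^K=P_K1_{\{|x|\le3\}}P_K$. Then $0\le\gamma^K\le1$ and $\Tr\gamma^K\lesssim K^n$. The density of $\wave|\nabla|^{-s}\gamma^K|\nabla|^{-s}e^{-it|\nabla|}$ is
\[\int_{|y|\le3}|k^K_t(x-y)|^2\,dy,\]
where $k^K_t$ is the kernel of $\wave|\nabla|^{-s}P_K$. We have $\|k_t^K\|_{L^2}^2=cK^{n-2s}$. For $|t|\le1$, the contribution of $|x|\ge2$ to this norm decays rapidly in $K$, by the rescaled form of \eqref{kernel}. So the density is $\gtrsim K^{n-2s}$ on $Z$ for large $K$.

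Now sum $K^{2s-n}\gamma^K$ over $L$ large values $K\in8^{\mathbb N}$. The summands act on orthogonal subspaces. Hence for $\alpha=n/(n-2s)$ the sum has $\Sch^\alpha$ norm $\lesssim L^{1/\alpha}$, while its density is $\gtrsim L$ on $Z$. Since $\alpha>1$, \eqref{onw} fails for this exponent and for all larger ones.

\end{document}
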